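\documentclass[11pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb,fullpage,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tcov}{t_{\mathsf{cov}}}
\newcommand{\tmix}{t_{\mathsf{mix}}}
\newcommand{\len}{\operatorname{len}}

\title{\textbf{Multiple Random Walks on Graphs:\\ A Tight Characterisation of the Worst-Case Cover Time}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How long do $k$ independent random walks need to cover a graph from worst-case start vertices? Alon, Avin, Kouck\'y, Kozma, Lotker and Tuttle asked in 2008 for a general characterisation of this time. Rivera, Sauerwald and Sylvester gave min-max bounds that are tight for many standard networks, and asked what can be guaranteed in general.

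First, we prove a min-max formula that determines the worst-case cover time up to universal constants, for every $k\geq 1$ and every finite irreducible Markov chain, reversible or not. The formula involves only the probabilities that a single walk gets from one vertex to another. Secondly, for undirected graphs we use majorising measures to turn the characterisation into a deterministic polynomial-time constant-factor approximation, valid for all $k$. This extends the algorithm of Ding, Lee and Peres for $k=1$. Finally, we show that the earlier upper bound, based on partial mixing, can be too large by a polynomial factor.
\end{abstract}

\section{Introduction}

Running several random walks in parallel is one of the simplest ways to explore a network faster. The gain is measured by the worst-case cover time $\tcov^{(k)}$. This is the expected time until $k$ independent walks have visited every vertex, maximised over their start vertices. Alon et al.~\cite{Multi} found that its dependence on $k$ varies greatly between graphs, and asked which property of the graph governs it.

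For a single walk, Ding, Lee and Peres \cite{DLP} determined the cover time $\tcov$ of every reversible chain up to constants, and gave a deterministic polynomial-time constant-factor approximation. For several walks, the bounds of \cite{Multi,ER09,ElsSau} are strongest when the walks are long enough to mix. Hermon and Sousi \cite{HS} settled that regime for reversible chains: $\tcov^{(k)}=\Theta(\tcov/k)$ whenever $k\leq \tcov/\tmix$, where $\tmix$ is the mixing time of the lazy chain.

To treat shorter walks, Rivera, Sauerwald and Sylvester \cite{RSS} introduced the partial mixing time $\tmix^{(\tilde k,k)}$, the first $t$ at which $P^t_{u,v}\geq (\tilde k/k)\pi(v)$ for all $u,v$. For lazy walks on $n$-vertex graphs and $k\leq n$ they proved
\begin{equation}\label{eq:RSS}
\tcov^{(k)}\leq 12\min_{1\leq \tilde k<k}\max\Big(\tmix^{(\tilde k,k)},\ \tcov^{(\tilde k)}(\pi)\Big),
\end{equation}
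where $\tcov^{(\tilde k)}(\pi)$ is the cover time from independent stationary vertices. They also proved lower bounds of a similar shape, which match \eqref{eq:RSS} on cycles, hypercubes and other networks. They asked for a general approximation guarantee or a counterexample, and suggested majorising measures as a tool.

\subsection{Our Contribution}

In Section \ref{sec:main} we associate with each set $A$ and time $t$ a \emph{local cover number} $\nu_t(A)$. Informally, it counts how many walks of length about $t$ should visit each vertex of $A$, on average, for all of $A$ to be covered. It is defined from the hitting probabilities between pairs of vertices of $A$.

\begin{itemize}
\item For every finite irreducible chain and every $k\geq1$, we prove in Theorem \ref{thm:main} that
\[
\tcov^{(k)}=\Theta\Big(\min\Big\{t\geq 1:\ \nu_t(A)\leq 2k\max_{y\in A}\PP_u[\tau_y\leq t]\ \text{ for all }u\text{ and }A\neq\emptyset\Big\}\Big).
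\]
The constants are universal and there is no error term. The right-hand side can also be written in the min-max form \eqref{eq:minmax}, which parallels \eqref{eq:RSS}.
\end{itemize}

Sections \ref{sec:compute} and \ref{sec:example} concern undirected graphs.

\begin{itemize}
\item We give a deterministic algorithm that approximates $\tcov^{(k)}$ within a universal constant factor, in time polynomial in $n$ and $\log k$ (Theorem \ref{thm:algo}).
\item We give graphs on which \eqref{eq:RSS} is too large by a factor $n^{1/6-o(1)}$ (Proposition \ref{prop:example}).
\end{itemize}

\subsection{Our Techniques and Their Origins}

The bound \eqref{eq:RSS} charges the time to reach the most remote part of the graph together with the time to cover the hardest part, although these parts may differ. We balance the two costs separately for each set. Reaching a set is measured with a fixed deadline, while covering it is measured with geometric lifetimes. The main step, Lemma \ref{lem:cover}, joins the two: it bounds the probability of missing a vertex of $A$ regardless of where the walks enter $A$.

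Geometric lifetimes were used for stationary multiple walks in \cite{RSS,HS}. The local cover number is built on Matthews' method of random orders \cite{Matthews}. We use a time-reversed form of that method (Lemma \ref{lem:orders}) as a single-walk tool; we include its short proof and claim no priority for it. Section \ref{sec:compute} relies on \cite{DLP} and on the approximate inclusion--exclusion idea of Linial and Nisan \cite{LN}. It also uses a concentration estimate of the kind proved for reversible chains by Zhai \cite{Zhai}.

\section{Notation \& Preliminaries}

Let $P$ be an irreducible transition matrix on a set $V$ of $n\geq2$ vertices, with stationary distribution $\pi$. A walk visits its start vertex at time $0$, and $\tau_y$ is the time of its first visit to $y$. We write $f\asymp g$ if $f=\Theta(g)$ with universal constants, and $\log$ is the natural logarithm.

For an integer $t\geq1$, a \emph{$t$-walk} is a walk that is killed with probability $1/(t+1)$ before each step. Its number of steps $\zeta$ is memoryless and satisfies $\PP[\zeta>t]\leq 1/e\leq\PP[\zeta\geq t]$. Put
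\[
a_t(x,y)=\PP_x[\tau_y\leq t],\qquad p_t(x,y)=\PP_x[\tau_y\leq\zeta],\qquad q_t(x,y)=1-p_t(x,y).
\]
The first argument may also be a start distribution, and we drop the subscript $t$ when it is fixed. Since $p(x,z)\geq p(x,y)p(y,z)$, the function $q$ satisfies the triangle inequality. Let $F_t(\mu,A)$ be the expected number of independent $t$-walks from $\mu$, run one after another, needed to visit all of $A$. We set $F_t(\mu,\emptyset)=0$.

\paragraph{Records.}
Let $\rho,\sigma$ be linear orders of a non-empty set $A$. Call $z\in A$ a \emph{record} if no vertex comes after $z$ in both orders. List the records as $z_1,\dots,z_r$ in the order $\rho$; in $\sigma$ they appear in reverse. Given a root $o\notin A$ and a cost function $c$, define
\[
\len_c(\rho,\sigma)=c(o,z_1)+\sum_{i=1}^{r-1}c(z_i,z_{i+1}).
\]
We use the following picture. The vertices are deleted in the order $\rho$. A token, which starts at $o$, always moves to the remaining vertex that is last in $\sigma$, and pays $c$ for each move. Its positions are $z_1,\dots,z_r$, and its total payment is $\len_c(\rho,\sigma)$.

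\begin{lemma}\label{lem:orders}
Let $Y$ be a finite irreducible chain, $o$ a state, and $A$ a non-empty set of other states. Let $h(x,y)$ be the expected number of visits to $o$ before $\tau_y$, starting from $x$. Let $N$ be the expected number of excursions from $o$ needed to cover $A$.
\begin{enumerate}[(i)]
\item If $\rho$ is the order of first visits to $A$ by $Y$ started at $o$, then $\E\len_h(\rho,\sigma)=N$ for every fixed $\sigma$.
\item If $\sigma$ is the order of first visits to $A$ by the time reversal of $Y$ started at $o$, then $\E\len_h(\rho,\sigma)=N$ for every fixed $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
When the token moves from $x$ to $y$, the chain is at $x$ and $y$ is determined by the past. The token then stays at $y$ until the chain arrives there. Summing over these legs with the strong Markov property gives (i).

Let $\varpi$ be the stationary distribution of $Y$. For $x,y\in A$, let $\Gamma(x,y)$ be $\varpi(o)/\varpi(y)$ times the expected number of visits to $y$ before $\tau_o$, starting from $x$. An excursion from $o$ visits $y$ with probability $1/\Gamma(y,y)$. Hence $h(o,y)=\Gamma(y,y)$ and $h(x,y)=\Gamma(y,y)-\Gamma(x,y)$, so
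\[
\len_h(\rho,\sigma)=\sum_{i\leq r}\Gamma(z_i,z_i)-\sum_{i<r}\Gamma(z_i,z_{i+1}).
\]
Time reversal transposes $\Gamma$. Thus $\len_h(\rho,\sigma)=\len_{h^*}(\sigma,\rho)$, where $h^*$ belongs to the reversed chain. Reversing an excursion does not change the set it visits, so both chains have the same $N$. Now (ii) is (i) for the reversed chain.
\end{proof}

The \emph{restart chain} from $\mu$ lives on $V\cup\{o\}$. It moves as a $t$-walk, goes to $o$ when killed, and jumps from $o$ to a vertex with law $\mu$. Its excursions from $o$ are independent $t$-walks from $\mu$. For this chain $N=F_t(\mu,A)$, and $h$ is
\begin{equation}\label{eq:H}
H_\mu(x,y)=\frac{q_t(x,y)}{p_t(\mu,y)},\qquad\text{with the convention }q_t(o,y)=1.
\end{equation}

\paragraph{Known results.}
The \emph{occupation identity} \cite[Proposition 2.3]{AF} concerns an integrable stopping time $T$ at which a chain is back at its start. It states that the expected number of visits to any state before $T$ equals $\E T$ times the stationary probability of that state.

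For a finite metric space, $\gamma_2(D,d)=\inf\max_{x\in D}\sum_{i\geq0}2^{i/2}\operatorname{diam}\mathcal A_i(x)$. The infimum is over successively finer partitions $\mathcal A_i$ of $D$ with $|\mathcal A_0|=1$ and $|\mathcal A_i|\leq 2^{2^i}$, and $\mathcal A_i(x)$ is the part containing $x$.

\begin{theorem}[{\cite[Theorems 1.5 and 1.9]{DLP}}]\label{thm:DLP}
Consider a reversible irreducible chain with commute times $\operatorname{com}$, and let $x\in D$. The expected time to cover $D$ from $x$ and then return to $x$ is $\asymp\gamma_2(D,\sqrt{\operatorname{com}})^2$. Moreover, $\gamma_2$ of a finite metric space can be approximated within a constant factor in deterministic polynomial time.
\end{theorem}

In \cite{DLP} the set $D$ is the whole state space. For general $D$, apply their result to the chain watched on $D$. This chain is reversible, and by the occupation identity both kinds of times are multiplied by the stationary mass of $D$.

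\section{Reaching Sets to Cover Them}\label{sec:main}

We state the results in Sections \ref{sec:nu} and \ref{sec:statement}, and prove them in Sections \ref{sec:lemmaproofs} and \ref{sec:mainproof}.

\subsection{Two Notions of Local Covering}\label{sec:nu}

\begin{definition}
The \emph{local cover number} of a non-empty set $A\subseteq V$ is
\[
\nu_t(A)=\max_{\sigma}\ \min_{\rho}\ \E\len_{q_t}(\rho,\sigma),
\]
where $\sigma$ ranges over random orders of $A$ and $\rho$ over fixed orders.
\end{definition}

The first move of the token costs $1$ and no move costs more. If either order is uniformly random, the expected number of records is $1+\frac12+\dots+\frac1{|A|}$. Therefore
\begin{equation}\label{eq:trivial}
1\leq\nu_t(A)\leq1+\log|A|.
\end{equation}

Our second notion is better suited to upper bounds and to computation. Let $B_t(x)=\{y:p_t(x,y)\geq1/2\}$. The fractional covering number $\chi_t(A)$ of $A$ by these sets is defined by
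\begin{equation}\label{eq:chi}
\frac1{\chi_t(A)}=\max_{\mu}\min_{y\in A}\mu\{x:y\in B_t(x)\}=\min_{\omega}\max_{x\in V}\omega(B_t(x)).
\end{equation}
Here $\mu$ and $\omega$ are probability measures on $V$ and $A$ respectively, and the second equality is linear programming duality. Put
\[
\nu^*_t(A)=\log\chi_t(A)+\max_{x\in V}F_t\big(x,A\cap B_t(x)\big).
\]
This quantity is at least $1$ and is non-decreasing in $A$.

\begin{lemma}\label{lem:local}
For every non-empty $A$ we have $\nu_t^*(A)\leq6\nu_t(A)$.
\end{lemma}

By a \emph{sequence of runs} we mean trajectories generated one after another as follows. First a start vertex and a length are chosen, possibly at random and depending on the past. The run then follows $P$ using fresh randomness. A run may also be declared empty.

\begin{lemma}\label{lem:cover}
Let $A$ be non-empty and consider a sequence of $m$ runs. Suppose that for every $y\in A$, and given any history of the earlier runs, each run has probability at least $\beta$ of visiting $y$ with at least $t$ steps left. Then
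\begin{enumerate}[(i)]
\item $\PP[A\text{ is not covered}]\leq\exp\big(F_t(x,A)-\beta m/14\big)$ for every $x\in V$,
\item $\PP[A\text{ is not covered}]\leq\exp\big(\nu_t^*(A)-\beta m/14\big)$.
\end{enumerate}
\end{lemma}

\subsection{Matching Upper and Lower Bounds}\label{sec:statement}

Define
\[
\kappa(t)=\max_{u\in V}\ \max_{\emptyset\neq A\subseteq V}\ \frac{\nu_t(A)}{\max_{y\in A}a_t(u,y)}\in[1,\infty],
\qquad
t_*^{(k)}=\min\{t\geq1:\kappa(t)\leq2k\}.
\]

\begin{theorem}\label{thm:main}
There is a universal constant $C$ such that, for every finite irreducible chain with at least two states and every $k\geq1$,
\[
\tfrac1{16}\,t_*^{(k)}\leq\tcov^{(k)}\leq C\,t_*^{(k)}.
\]
\end{theorem}

For comparison with \eqref{eq:RSS}, define for real $\tilde k$
\[
t_{\mathsf{reach}}^{(\tilde k,k)}(A)=\inf\Big\{t\geq1:\min_u\max_{y\in A}a_t(u,y)\geq\frac{\tilde k}{2k}\Big\},
\qquad
t_{\mathsf{loc}}^{(\tilde k)}(A)=\inf\{t\geq1:\nu_t(A)\leq\tilde k\}.
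\]
Since $a_t$ is non-decreasing and $\nu_t$ is non-increasing in $t$, we have
\begin{equation}\label{eq:minmax}
t_*^{(k)}=\max_{\emptyset\neq A\subseteq V}\ \min_{1\leq\tilde k\leq2k}\ \max\Big(t_{\mathsf{reach}}^{(\tilde k,k)}(A),\ t_{\mathsf{loc}}^{(\tilde k)}(A)\Big).
\end{equation}

We prove the upper bound in a form that tolerates constant-factor errors. Let $\kappa^*(t)$ be defined as $\kappa(t)$, with $\nu^*_t$ in place of $\nu_t$.

\begin{proposition}\label{prop:upper}
For every $\lambda\geq1$ there is a constant $C(\lambda)$ such that $\kappa^*(t)\leq\lambda k$ implies $\tcov^{(k)}\leq C(\lambda)\,t$.
\end{proposition}

\subsection{Proofs of Lemmas in Section \ref{sec:nu}}\label{sec:lemmaproofs}

\begin{proof}[Proof of Lemma \ref{lem:local}]
First, $\nu$ is non-decreasing in $A$. Indeed, extend an order $\sigma$ of a subset by putting the other vertices first. The token then makes all of its previous moves, possibly followed by more.

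For targets in $B(x)$ we have $q\geq H_x/2$. So the random order of Lemma \ref{lem:orders}(ii) gives $\nu(A)\geq F(x,A\cap B(x))/2$.

Next take an optimal $\omega$ in \eqref{eq:chi}, and sample $r=\lfloor\sqrt{\chi(A)}\rfloor$ independent vertices $y_i$ from it. The probability that $y_j\in B(y_i)$ for some $i\neq j$ is at most $r(r-1)/\chi(A)<1$. Hence $A$ contains $r$ distinct vertices with $q>1/2$ for every ordered pair. A uniformly random order of these vertices gives $\nu(A)\geq\frac12\log(r+1)\geq\frac14\log\chi(A)$. Adding the two bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cover}]
Fix an order $\sigma$ of $A$. Delete each vertex when it is first visited, and let the token pay $q$. Let $c_i$ be the amount paid during run $i$, with $c_i=\infty$ if $A$ is covered by the end of that run.

Suppose that $A$ is not covered before run $i$, and that the token is at $y_0$. With probability at least $\beta$, the run reaches $y_0$ with at least $t$ steps left. Measure time from this moment. For the analysis, continue the trajectory forever and take an independent lifetime $\zeta$ of a $t$-walk.

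Let $y_1,y_2,\dots$ be the subsequent positions of the token. Let $T_j$ be the time at which $y_j$ is visited, with $T_0=0$, and put $Q_j=\sum_{l\leq j}q(y_{l-1},y_l)$. Both $y_j$ and $Q_j$ are known at time $T_{j-1}$. As $\zeta$ is memoryless,
\[
\PP\big[\exists j:\ T_{j-1}\leq\zeta<T_j,\ Q_j\leq\tfrac14\big]
=\E\sum_j\mathbf 1\{T_{j-1}\leq\zeta,\ Q_j\leq\tfrac14\}\,q(y_{j-1},y_j)\leq\tfrac14 .
\]
Outside this event, by time $\zeta$ either $A$ is covered or the token has paid more than $1/4$. So with probability at least $3/4-1/e>1/3$, one of these happens within $t$ steps. Consequently
\[
\E[e^{-c_i}\mid\text{earlier runs}]\leq1-\tfrac\beta3(1-e^{-1/4})\leq e^{-\beta/14}.
\]

Let $\rho$ be the order of first visits, followed by the unvisited vertices in a fixed order. If $A$ is not covered, then $\sum_ic_i\leq\len_q(\rho,\sigma)\leq\len_{H_x}(\rho,\sigma)$. Thus
\[
\E\big[\mathbf 1\{A\text{ is not covered}\}\,e^{-\len_{H_x}(\rho,\sigma)}\big]\leq e^{-\beta m/14}.
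\]
Now draw $\sigma$, independently of the runs, as in Lemma \ref{lem:orders}(ii) for the restart chain from $x$. By Jensen's inequality, $\E_\sigma e^{-\len_{H_x}(\rho,\sigma)}\geq e^{-F(x,A)}$ for every $\rho$. This proves (i).

For (ii), draw $x$ independently from an optimal $\mu$ in \eqref{eq:chi}. Any unvisited vertex of $A$ lies in $B(x)$ with probability at least $1/\chi(A)$. Hence
\[
\PP[A\text{ is not covered}]\leq\chi(A)\max_x\PP[A\cap B(x)\text{ is not covered}],
\]
and we apply (i) to $A\cap B(x)$.
\end{proof}

\subsection{Proofs of the Upper and Lower Bounds}\label{sec:mainproof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
The hypothesis says that, for every $v\in V$ and every non-empty $A$,
\begin{equation}\label{eq:hyp}
\nu_t^*(A)\leq\lambda k\max_{y\in A}a_t(v,y).
\end{equation}
In particular, $\lambda k\,a_t(v,y)\geq1$ for all $v,y$.

First consider $m$ independent walks of length $2t$ from a common vertex $z$. The sets $\{y:2^{j-1}<\lambda k\,a_t(z,y)\leq2^j\}$, for $j\geq0$, partition $V$. Applying \eqref{eq:hyp} and Lemma \ref{lem:cover}(ii) to each of them gives
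\begin{equation}\label{eq:common}
\PP[V\text{ is not covered}]\leq\sum_{j\geq0}\exp\Big(2^j\Big(1-\frac m{28\lambda k}\Big)\Big).
\end{equation}
Set $\eta=10^{-4}/\lambda$. Choose an integer $K=K(\lambda)\geq1/\eta$ such that \eqref{eq:common} is at most $\eta/4$ whenever $m\geq\eta Kk/8$, and put $T=Kt$.

Now fix arbitrary start vertices $u_1,\dots,u_k$. We show that the walks cover $V$ within $T+2t$ steps with probability at least $\eta/4$. Repeating the attempt from the current positions then gives $\tcov^{(k)}\leq4(K+2)t/\eta$.

Cut each walk into the segments $[jt,(j+1)t]$ for $0\leq j<K$. Let $\mu$ be the law of the first vertex of a segment chosen uniformly from all $Kk$ segments.

\medskip\noindent\textbf{Case (i)} [$a_t(\mu,z)\geq\eta$ for some $z$]\textbf{:}
The expected fraction of segments that visit $z$ is at least $\eta$. So with probability at least $\eta/2$, at least $\eta Kk/2$ segments do so.

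Reveal the walks one after another. Whenever a walk is at $z$, at a time at most $T$ that is not contained in an earlier piece, cut out its next $2t$ steps as a new piece. By the strong Markov property, these pieces, followed by fresh copies, form a sequence of independent walks from $z$. A piece meets at most four segments, so with probability at least $\eta/2$ there are at least $\lceil\eta Kk/8\rceil$ pieces. By \eqref{eq:common}, $V$ is covered with probability at least $\eta/2-\eta/4$.

\medskip\noindent\textbf{Case (ii)} [$a_t(\mu,y)<\eta$ for all $y$]\textbf{:}
Let $b(y)$ be a median of $a_T(u_1,y),\dots,a_T(u_k,y)$. We claim that
\begin{equation}\label{eq:median}
\mu\{v:a_t(v,y)\leq4\eta b(y)\}\geq1/8\qquad\text{for all }y.
\end{equation}
If $b(y)\geq1/2$, this follows from Markov's inequality. Otherwise consider a walk $X$ from a vertex $u_i$ with $a_T(u_i,y)\leq b(y)$; at least half of the indices $i$ qualify. For $J$ uniform in $\{0,\dots,K-1\}$, we have $\PP[\tau_y>Jt]\geq1/2$ and
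\[
\E\big[\mathbf 1\{\tau_y>Jt\}\,a_t(X_{Jt},y)\big]=\tfrac1K\,\PP_{u_i}[0<\tau_y\leq T]\leq\eta b(y).
\]
By Markov's inequality, $a_t(X_{Jt},y)\leq4\eta b(y)$ with probability at least $1/2-1/4$. This proves \eqref{eq:median}.

It follows that $4\eta\lambda k\,b(y)\geq1$ for all $y$. So the sets $V_j=\{y:2^{j-1}<4\eta\lambda k\,b(y)\leq2^j\}$, for $j\geq0$, partition $V$. Put $V_j(v)=\{y\in V_j:\lambda k\,a_t(v,y)\leq2^j\}$. By \eqref{eq:hyp}, $\nu_t^*(V_j(v))\leq2^j$ whenever this set is non-empty. By \eqref{eq:median}, each $y\in V_j$ lies in $V_j(v)$ with probability at least $1/8$ when $v$ has law $\mu$.

Reveal $m=\lceil k/4\rceil$ of the walks, each of length $T+2t$, sampling their indices uniformly without replacement. For any $y$, at least $k/4$ unused indices satisfy $a_T(u_i,y)\geq b(y)$ at every stage. Thus Lemma \ref{lem:cover} applies to subsets of $V_j$ with $\beta=2^j/(32\eta\lambda k)$, and $\beta m/14\geq5\cdot2^j$. Drawing $v$ independently of the walks, we obtain
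\[
\PP[V\text{ is not covered}]\leq8\sum_{j\geq0}\max_v\PP[V_j(v)\text{ is not covered}]\leq8\sum_{j\geq0}e^{-4\cdot2^j}<\tfrac12.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The upper bound follows from Lemma \ref{lem:local} and Proposition \ref{prop:upper} with $\lambda=12$.

For the lower bound put $L=\lfloor4\tcov^{(k)}\rfloor$ and $t=4L$. We show that $\kappa(t)\leq2k$. Fix $u$ and $A$. Run independent $t$-walks from $u$ one after another, stopping each after $t$ steps if it is still alive. Let $N$ be the number of walks needed to cover $V$. Each walk makes at least $L$ steps with probability at least $3/4$. By Markov's inequality, $k$ such walks cover $V$ with probability at least $3/4$. Wald's identity gives $\E N\leq(4/3)^2k\leq2k$.

Let $\alpha=\max_{y\in A}a_t(u,y)$, and let $\rho$ be the order of first visits to $A$. Fix an order $\sigma$ and follow the token. Reaching its first position takes at least $1/\alpha$ walks in expectation. After a move from $x$ to $y$, the current walk is at $x$ and misses $y$ with probability at least $q_t(x,y)$. In that case at least $1/\alpha$ further walks are needed in expectation to reach $y$. Hence $\E N\geq\E\len_{q_t}(\rho,\sigma)/\alpha$.

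Averaging over an optimal random order $\sigma$ gives $\nu_t(A)\leq\alpha\,\E N\leq2k\alpha$. Thus $t_*^{(k)}\leq t\leq16\,\tcov^{(k)}$.
\end{proof}

\section{Computing the Cover Time of Undirected Graphs}\label{sec:compute}

\subsection{Statement of the Results}

\begin{theorem}\label{thm:algo}
There is a deterministic algorithm which, given a connected $n$-vertex graph and $k\geq1$, approximates $\tcov^{(k)}$ for simple or lazy random walks within a universal constant factor. It runs in time polynomial in $n$ and $\log k$.
\end{theorem}

The number $\chi_t(A)$ is given by a linear program. So the task is to estimate $F=F_t(u,A)$ for a non-empty set $A\subseteq B_t(u)$. Fix such $t,u,A$, and assume that $P$ is reversible. We reduce $F$ to an explicit chaining term and the same quantity for a very small subset of $A$.

Let $w(y)=p(\pi,y)\in[\pi(y),1]$. If $G(x,y)$ is the expected number of visits to $y$ by a $t$-walk from $x$, then $p(x,y)=G(x,y)/G(y,y)$ and $w(y)=(t+1)\pi(y)/G(y,y)$. Reversibility therefore gives
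\begin{equation}\label{eq:rev}
w(x)p(x,y)=w(y)p(y,x).
\end{equation}
The \emph{levels} of $A$ are the non-empty sets $A_j=\{y\in A:2^{-j-1}<w(y)\leq2^{-j}\}$. Their number $M$ is at most $1+\log_2(1/\min_y\pi(y))$, which is $O(\log n)$ for a graph.

We use the metric $d(x,y)=q(x,y)+q(y,x)$, and write $\gamma(D)=\gamma_2(D,\sqrt d)^2$. List each level so that every vertex maximises the distance to the set of its predecessors. For $\ell\geq1$, let $S_j(\ell)$ consist of the first $\min(2^\ell,|A_j|)$ vertices, and let $r_j(\ell)=\max_{y\in A_j}d(y,S_j(\ell))$. Distinct vertices of $S_j(\ell)$ are at distance at least $r_j(\ell)$. Define
\[
\delta_j(\ell)=\ell\,r_j(\ell)+\max_{x\in S_j(\ell)}\gamma\big(\{y\in A_j:d(x,y)\leq r_j(\ell)\}\big),
\qquad
s_j(\ell)=\frac{\ell}{\log(1+\ell/\delta_j(\ell))},
\]
with $s_j(\ell)=0$ if $\delta_j(\ell)=0$. Finally, let $\ell_0$ be the least positive integer with $16^{\ell_0}\geq M$, and put
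\[
S=\bigcup_jS_j(\ell_0),\qquad
\Lambda=\max_{1\leq\ell\leq\ell_0}\ \max_{|J|=16^{\ell-1}}\ \min_{j\in J}s_j(\ell),
\]
where $J$ ranges over sets of levels. Note that $|S|\leq2M^{5/4}$.

\begin{theorem}\label{thm:core}
For every reversible chain and every non-empty $A\subseteq B_t(u)$,
\[
F_t(u,A)\asymp\Lambda+F_t(u,S).
\]
\end{theorem}

\subsection{Two Lemmas on Local Times}

Run the restart chain from $u$, beginning at $o$. Write $H=H_u$, so that $q\leq H\leq2q$ for targets in $A$. Give each visit to $y$ an independent exponential weight of mean $1/G(u,y)$, and let the \emph{local time} $L_y$ be the total weight so far.

Each walk adds $1$ to $L_y$ on average. If it visits $y\in A$, it adds an exponential amount of mean $1/p(u,y)\in[1,2]$. By the occupation identity, during a closed tour the expected local time at any vertex equals the expected number of visits to $o$.

\begin{lemma}\label{lem:ball}
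There are universal constants $0<c_0\leq1\leq C_0$ with the following property. Let $x\in D\subseteq A_j$ and $r>0$, with $d(x,y)\leq r$ for all $y\in D$. Let $\xi$ be the value of $L_x$ when $D\setminus\{x\}$ has been covered. Then there is a number $\theta\leq3F$ such that $c_0\gamma(D)\leq\theta\leq C_0\gamma(D)$ and
\[
\E e^{\xi/(4r)}\leq e^{\theta/(2r)},\qquad \E e^{-\xi/(2r)}\leq e^{1/2-\theta/(4r)}.
\]
\end{lemma}

\begin{proof}
We may assume that $|D|\geq2$. For $\mu\in\{u,\pi\}$, consider the restart chain from $\mu$, begun at $x$. Let $\theta_\mu$ be its expected number of visits to $o$ while it covers $D$ and returns to $x$. We take $\theta=\theta_u$. Clearly $\theta\leq F+H(o,x)\leq3F$.

For orders $\rho,\sigma$ of $D\setminus\{x\}$, let $T_\mu(\rho,\sigma)$ be the $H_\mu$-length of the closed tour from $x$ through the records. Apply Lemma \ref{lem:orders} with root $x$, and convert visits to $x$ into visits to $o$ by the occupation identity. This gives random orders $\rho_\mu,\sigma_\mu$ such that
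\begin{equation}\label{eq:tour}
\E T_\mu(\rho_\mu,\sigma)=\theta_\mu=\E T_\mu(\rho,\sigma_\mu)\qquad\text{for all fixed }\rho,\sigma.
\end{equation}
On $A_j$ we have $H_u\asymp q\asymp2^{-j}H_\pi$. Evaluating both tour lengths at an independent pair $(\rho_u,\sigma_\pi)$ shows that $\theta\asymp2^{-j}\theta_\pi$.

The restart chain from $\pi$ is reversible, and its mean return time to $o$ is $t+2$. So its commute times on $D$ are $\asymp(t+2)2^jd$, and its cover-and-return time for $D$ is $(t+2)\theta_\pi$. Theorem \ref{thm:DLP} now gives $\theta\asymp\gamma(D)$.

For the exponential moments, fix $\sigma$ and split the trajectory into legs that end at the successive records. On a leg towards $z$, the local time gained at $x$ is zero unless the leg visits $x$. If it does, the gain is exponential with mean $R=H(x,z)+H(z,x)\leq2r$. Let $h$ be the mean gain given the past. The moment generating function of the gain at $\lambda<1/R$ is then $1+\lambda h/(1-\lambda R)$. This is at most $e^{h/(2r)}$ for $\lambda=1/(4r)$, and at most $e^{-h/(4r)}$ for $\lambda=-1/(2r)$.

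If the first leg began at $x$, the means $h$ would sum to $T_u(\rho,\sigma)$, where $\rho$ is the order of first visits. Beginning at $o$ lowers the first mean by an amount in $[0,2r]$. Multiplying over the legs gives
\[
\E\exp\Big(\frac\xi{4r}-\frac{T_u(\rho,\sigma)}{2r}\Big)\leq1,\qquad
\E\exp\Big(\frac{T_u(\rho,\sigma)}{4r}-\frac\xi{2r}\Big)\leq e^{1/2}.
\]
Average over an independent $\sigma=\sigma_u$, and use Jensen's inequality with \eqref{eq:tour}.
\end{proof}

Call $X\subseteq A$ \emph{scattered} if its vertices lie in distinct levels whose indices are congruent modulo $4$.

\begin{lemma}\label{lem:scatter}
Let $X$ be scattered and $\eps>0$. After $m\geq1$ walks,
\[
\PP\Big[\min_{x\in X}L_x\geq\eps\Big]\leq\frac14+\exp\Big(-\frac{|X|}2\Big(1+\frac{32m}\eps\Big)^{-16m}\Big).
\]
\end{lemma}

\begin{proof}
List the visits of each walk to $X$, and group consecutive visits to the same vertex into a block. Condition on the sequence of vertices of the blocks in each walk. The local times of the blocks are then independent exponentials, and those at $x$ have mean $e_x=(1-\phi_x)/p(u,x)$. Here $\phi_x$ is the probability that a $t$-walk from $x$ visits $X\setminus\{x\}$ and afterwards returns to $x$.

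By \eqref{eq:rev}, $p(x,y)p(y,x)\leq2^{1-|i-j|}$ for $x\in A_i$ and $y\in A_j$. So $\phi_x\leq2\sum_{i\geq1}2^{1-4i}<1/2$, and $e_x\in[1/2,2]$.

The expected number of blocks at $x$ is $m/e_x\leq2m$. By Markov's inequality, with probability at least $3/4$, at least half of the vertices of $X$ have at most $16m$ blocks. Under our conditioning, these vertices satisfy $L_x<\eps$ independently, each with probability at least $(1-e^{-\eps/(32m)})^{16m}\geq(1+32m/\eps)^{-16m}$.
\end{proof}

\subsection{Proof of the Upper Bound in Theorem \ref{thm:core}}

Put $s=\lceil\Lambda+F_t(u,S)\rceil$, $K_1=\lceil2C_0\rceil+40$ and $K=K_1+10$. It suffices to show that $m=168(K+4)s$ walks cover $A$ with probability at least $1/2$.

We first show that every vertex of $S$ is likely to be visited by $Ks$ walks. Discard each walk independently with probability $1/2$. Lemma \ref{lem:cover}(i) applies with $\beta=1/12<1/(4e)$, so the remaining walks fail to cover $S$ with probability at most $e^{s-m/168}$. If a vertex is visited by fewer than $Ks$ walks, these are all discarded with probability at least $2^{-Ks}$. Hence
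\begin{equation}\label{eq:counts}
\PP[\text{some vertex of $S$ is visited by fewer than $Ks$ walks}]\leq2^{Ks}e^{s-m/168}\leq e^{-3}.
\end{equation}

For each level let $\ell_j$ be the largest $\ell\leq\ell_0$ with $s_j(\ell)\leq\Lambda$. It exists because $\ell=1$ qualifies. At most $16^\ell$ levels have $\ell_j=\ell$. For $\ell=\ell_0$ this holds by the choice of $\ell_0$, and for smaller $\ell$ it holds because all these levels satisfy $s_j(\ell+1)>\Lambda$.

Fix $j$, and abbreviate $\ell=\ell_j$, $r=r_j(\ell)$ and $\delta=\delta_j(\ell)$. If $r=0$ then $A_j\subseteq S$, so assume that $r>0$. Let $x\in S_j(\ell)$, and let $D$ be the ball of radius $r$ about $x$ in $A_j$. In an infinite sequence of walks, let $\Sigma$ be the local time added at $x$ by the first $Ks$ walks that visit it. Since $s\log(1+\ell/\delta)\geq\ell$, a Chernoff bound gives
\[
\PP[\Sigma\leq K_1\delta]\leq e^{K_1\ell}(1+\ell/\delta)^{-Ks}\leq e^{-10\ell}.
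\]
Since $\gamma(D)\leq\delta$ and $\ell r\leq\delta$, Lemma \ref{lem:ball} gives
\[
\PP[\xi>K_1\delta]\leq e^{(2C_0-K_1)\delta/(4r)}\leq e^{-10\ell}.
\]
If neither of these events occurs and $Ks$ of the $m$ walks visit $x$, then $L_x>\xi$ and so $D$ is covered. The balls $D$ cover $A_j$. Together with \eqref{eq:counts}, the probability that $A$ is not covered is at most
\[
e^{-3}+\sum_{\ell\geq1}16^\ell\cdot2^\ell\cdot2e^{-10\ell}<\tfrac12.
\]
This proves the upper bound.\qed

\subsection{Proof of the Lower Bound in Theorem \ref{thm:core}}

Clearly $F_t(u,S)\leq F$. Let $\ell$ and $J$ attain the maximum defining $\Lambda$, and drop $\ell$ from the notation $\delta_j,r_j,S_j$. Suppose that $\Lambda\geq KF$. We derive a contradiction when $K$ is a sufficiently large universal constant.

We first check that $\ell$ is large. If $r_j>0$, take the largest $i$ for which the partition $\mathcal A_i$ in the definition of $\gamma_2$ must have fewer than $2^\ell$ parts. Then $2^i\geq\ell/2$ and two vertices of $S_j$ share a part, so $\ell r_j\leq2\gamma(A_j)$. Lemma \ref{lem:ball} now gives $\delta_j\leq3\gamma(A_j)\leq9F/c_0$. Since $s_j(\ell)\leq\ell+\delta_j$, it follows that $\ell\geq KF/2\geq K/2$.

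Put
\[
\delta=\min_{j\in J}\delta_j>0,\qquad K_2=\frac{32}{c_0},\qquad\eps=\frac\delta{100K_2},\qquad m=\lceil8F\rceil .
\]
Then $1+\ell/\delta=e^{\ell/\Lambda}$. For large $K$ we have $32m/\eps\leq\ell/\delta$, and so $(1+32m/\eps)^{16m}\leq e^{16m\ell/\Lambda}\leq e^{\ell/40}$. By Lemma \ref{lem:scatter}, after $m$ walks
\begin{equation}\label{eq:contra}
\PP\Big[\min_{x\in X}L_x\geq\eps\Big]\leq\tfrac13\qquad\text{for every scattered $X$ with }|X|\geq e^{\ell/20}.
\end{equation}
At least $|J|/8\geq2^\ell$ levels of $J$ have congruent indices modulo $4$ and fall under the same one of the following two cases. We use only these levels.

\medskip\noindent\textbf{Case (i)} [$\delta_j\geq K_2\ell r_j$]\textbf{:}
Take $\lceil e^{\ell/20}\rceil$ of the levels. Each contains a ball $D_j$, of radius $r_j>0$ and centre $x_j$, with $\gamma(D_j)\geq\delta_j/2$. The number $\theta$ of Lemma \ref{lem:ball} satisfies $\theta\geq c_0\delta_j/2\geq\max(4\eps,16\ell r_j)$. Hence the corresponding local time $\xi_j$ satisfies
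\[
\PP[\xi_j<\eps]\leq e^{1/2-\theta/(8r_j)}\leq e^{1/2-2\ell}.
\]
The $m$ walks cover $A$ with probability at least $7/8$, and in that event $L_{x_j}\geq\xi_j$ for all $j$. A union bound now contradicts \eqref{eq:contra}.

\medskip\noindent\textbf{Case (ii)} [$\delta_j<K_2\ell r_j$]\textbf{:}
Put $r=\delta/(K_2\ell)$, so that $r<r_j\leq2$ and $\eps=\ell r/100$. We first find a large scattered set whose vertices are far from each other in both directions.

Each $S_j$ has $2^\ell$ vertices at pairwise distance at least $r$. Split $(2^{-j-1},2^{-j}]$ into $\lceil2/r\rceil$ equal intervals. Their number is at most $1+2K_2e^{\ell/\Lambda}\leq2^{\ell/2}$. So there is a set $U_j\subseteq S_j$ of at least $2^{\ell/2}$ vertices on which $w$ varies by a factor of at most $1+r/2$. By \eqref{eq:rev}, distinct $y,y'\in U_j$ satisfy $|q(y,y')-q(y',y)|\leq r/2$, and therefore $q(y,y')\geq r/4$.

A $t$-walk from any vertex $x$ misses at least one of $y,y'$ with probability at least $r/4$, as one sees by conditioning on the first of them that it visits. Thus at most one $y\in U_j$ has $q(x,y)<r/8$. Choose a uniform vertex of $U_j$, independently for $\lfloor2^{\ell/4}\rfloor$ of the levels. The expected number of ordered pairs with $q<r/8$ is less than $1$. Hence there is a scattered set $X$ of size $\lfloor2^{\ell/4}\rfloor$ such that $H(x,y)\geq r/8$ for all distinct $x\in X\cup\{o\}$ and $y\in X$.

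Give each $x\in X$ an independent exponential threshold $\eta_x$ of mean $r/8$, and delete $x$ when $L_x$ reaches $\eta_x$. Follow a token that uses the random order of Lemma \ref{lem:orders}(ii) for $X$. When it moves from $x$ to $y$, the chain is at $x$ and the remaining threshold of $y$ is again exponential with mean $r/8$.

After reaching $y$, the chain completes $G(u,y)r/8$ excursions from $y$ on average before $y$ is deleted. Each of them contains $1/G(u,y)$ visits to $o$ on average. So the expected number of new walks between the token's move and the deletion of $y$ is $H(x,y)+r/8\leq2H(x,y)$. By Lemma \ref{lem:orders}(ii), all thresholds are reached after at most $2F_t(u,X)\leq2F$ walks in expectation. They are therefore reached within $m$ walks with probability at least $3/4$.

On the other hand, $X'=\{x\in X:\eta_x\geq\eps\}$ is independent of the local times. Its size is binomial with mean $|X|e^{-0.08\ell}\geq e^{0.09\ell}$, so $|X'|\geq e^{\ell/20}$ with probability at least $9/10$. By \eqref{eq:contra}, all thresholds are reached within $m$ walks with probability at most $1/3+1/10$. This is a contradiction.\qed

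\subsection{The Algorithm}

\begin{proof}[Proof of Theorem \ref{thm:algo}]
We have $t_*^{(k)}\leq16\,\tcov=O(n^3)$, see \cite[Chapter 6]{AF}, so only $t=O(n^3)$ need be considered. For these $t$, all values of $a_t$ and $p_t$ can be computed exactly in polynomial time. Square roots and logarithms below are needed only up to constant factors.

Let $A\subseteq B_t(u)$. The levels and the set $S$ are computed directly. By Theorem \ref{thm:DLP}, each $\delta_j(\ell)$ can be approximated within a constant factor. The same then holds for $\Lambda$, because $\log(1+z/c)\geq\log(1+z)/c$ for $c\geq1$ and $z\geq0$.

To approximate $F_t(u,S)$ we follow \cite{LN}. Let $b=|S|=O(\log^{5/4}n)$, let $\mathsf T$ be the Chebyshev polynomial of degree $\Delta=\lceil3\sqrt b\rceil$, and put
\[
f(z)=\frac{\mathsf T(1+(1-z)/b)}{\mathsf T(1+1/b)}.
\]
The denominator is at least $1+\Delta^2/b\geq10$. So $f(0)=1$ and $|f|\leq1/10$ on $[1,b]$. If $Z_m$ counts the vertices of $S$ missed by $m$ walks, then $\E f(Z_m)$ is within $1/10$ of $\PP[Z_m=0]$. It is an explicit linear combination of the numbers
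\[
\E\binom{Z_m}i=\sum_{D\subseteq S,\ |D|=i}\PP[\text{a $t$-walk from $u$ avoids }D]^m,\qquad 0\leq i\leq\Delta.
\]
There are $b^{O(\sqrt b)}=n^{o(1)}$ terms, and each is found by solving a linear system. The least $m$ with $\E f(Z_m)\geq1/2$ satisfies $\frac25F_t(u,S)\leq m\leq\lceil4F_t(u,S)\rceil\leq8b$.

By Theorem \ref{thm:core} and \eqref{eq:chi}, we can now approximate $\nu^*_t(A)$ for any $A$. Since $\nu_t^*$ is monotone, the maximum defining $\kappa^*(t)$ is attained on one of the $n^2$ sets $\{y:a_t(u,y)\leq a_t(u,z)\}$ with $u,z\in V$. We can therefore compute $\hat\kappa(t)$ with $\kappa^*(t)\leq\hat\kappa(t)\leq C_1\kappa^*(t)$, for a universal constant $C_1$.

Output the least $t$ with $\hat\kappa(t)\leq12C_1k$. Lemma \ref{lem:local} and Theorem \ref{thm:main} give $t\leq t_*^{(k)}\leq16\,\tcov^{(k)}$. Proposition \ref{prop:upper} gives $\tcov^{(k)}\leq C(12C_1)\,t$.
\end{proof}

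\section{Application to a Chain of Three Cliques}\label{sec:example}

Take cliques $Q_1,Q_2,Q_3$ with $(n-1)/3$ vertices each. Join $Q_1$ to $Q_2$ and $Q_2$ to $Q_3$ by single edges, and attach a leaf to $Q_2$, so that the three bridges have distinct endpoints. From $Q_1$, the most remote clique is $Q_3$, while the vertex that stationary walks find hardest to hit is the leaf.

\begin{proposition}\label{prop:example}
For $k=n$ lazy walks on this graph, $\tcov^{(k)}=O(n^{3/2}\sqrt{\log n})$, whereas the right-hand side of \eqref{eq:RSS} is $\Omega(n^{5/3})$.
\end{proposition}

\begin{proof}
Inside a clique, each step goes to any given other vertex with probability $\Theta(1/n)$. Each stay at a clique endpoint of a bridge ends by crossing that bridge with probability $\Theta(1/n)$. So for $n\leq t\leq n^2$, a walk started anywhere in a clique
\begin{itemize}
\item leaves the clique within $t$ steps with probability $O(t/n^2)$,
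\item first leaves it by a given bridge, within $t/4$ steps, with probability $\Omega(t/n^2)$,
\item visits a given vertex of the clique within $t/4$ steps with probability $\Omega(1)$.
\end{itemize}
Reaching any target needs at most two exits from a clique. Hence $a_t(u,y)=\Omega(t^2/n^4)$ for all $u,y$. By \eqref{eq:trivial}, $\kappa(t)=O(n^4\log n/t^2)$, and Theorem \ref{thm:main} gives the first claim.

A walk from $Q_1$ reaches $Q_3$ within $t\geq n$ steps with probability $O(t^2/n^4)$. As $\pi(Q_3)=\Omega(1)$, this gives $\tmix^{(\tilde k,k)}=\Omega(n^{3/2}\tilde k^{1/2})$. The leaf has stationary mass $O(n^{-2})$, so a union bound gives $\tcov^{(\tilde k)}(\pi)=\Omega(n^2/\tilde k)$. The larger of these two times is at least of order $(n^{3/2}\tilde k^{1/2})^{2/3}(n^2/\tilde k)^{1/3}=n^{5/3}$.
\end{proof}

\section{Conclusion \& Open Problems}

Up to universal constants, $k$ walks cover a chain from every starting configuration as soon as each set can be reached by as many walks as its local cover number requires. This gives the characterisation sought in \cite{Multi,RSS}. Proposition \ref{prop:example} shows that the bound \eqref{eq:RSS} does not have such a guarantee.

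Theorem \ref{thm:main} holds for all irreducible chains, but we have proved Theorem \ref{thm:algo} only for undirected, unweighted graphs. We have made no attempt to optimise the constants. It would be interesting to find the leading constant of $\tcov^{(k)}$ when the walks are shorter than the mixing time. Another question is to characterise the expected cover time from prescribed start vertices, where doubling $k$ can change the answer by an unbounded factor.

\begin{thebibliography}{99}

\bibitem{AF} D.~Aldous and J.~A.~Fill. \emph{Reversible Markov Chains and Random Walks on Graphs}. Unfinished monograph, 2002, recompiled 2014.

\bibitem{Multi} N.~Alon, C.~Avin, M.~Kouck\'y, G.~Kozma, Z.~Lotker and M.~R.~Tuttle. Many random walks are faster than one. \emph{Combin. Probab. Comput.} 20 (2011), 481--502. Conference version in SPAA 2008.

\bibitem{DLP} J.~Ding, J.~R.~Lee and Y.~Peres. Cover times, blanket times, and majorizing measures. \emph{Ann. of Math.} 175 (2012), 1409--1471. arXiv:1004.4371.

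\bibitem{ER09} K.~Efremenko and O.~Reingold. How well do random walks parallelize? In \emph{APPROX--RANDOM 2009}, 476--489.

\bibitem{ElsSau} R.~Els\"asser and T.~Sauerwald. Tight bounds for the cover time of multiple random walks. \emph{Theoret. Comput. Sci.} 412 (2011), 2623--2641.

\bibitem{HS} J.~Hermon and P.~Sousi. Covering a graph with independent walks. arXiv:2104.00665, 2021.

\bibitem{LN} N.~Linial and N.~Nisan. Approximate inclusion-exclusion. \emph{Combinatorica} 10 (1990), 349--365.

\bibitem{Matthews} P.~Matthews. Covering problems for Markov chains. \emph{Ann. Probab.} 16 (1988), 1215--1228.

\bibitem{RSS} N.~Rivera, T.~Sauerwald and J.~Sylvester. Multiple random walks on graphs: mixing few to cover many. \emph{Combin. Probab. Comput.} 32 (2023), 594--637. arXiv:2011.07893.

\bibitem{Zhai} A.~Zhai. Exponential concentration of cover times. \emph{Electron. J. Probab.} 23 (2018). arXiv:1407.7617.

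\end{thebibliography}

\end{document}
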